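\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{subsection}

\newcommand{\nc}{\newcommand}
\nc{\on}{\operatorname}
\nc{\BC}{\mathbb C}\nc{\BA}{\mathbb A}\nc{\BV}{\mathbb V}\nc{\Gm}{\mathbb G_m}
\nc{\bO}{\mathbf O}\nc{\bF}{\mathbf F}
\nc{\CA}{\mathcal A}\nc{\CB}{\mathcal B}\nc{\CC}{\mathcal C}\nc{\CF}{\mathcal F}
\nc{\CG}{\mathcal G}\nc{\CH}{\mathcal H}\nc{\CK}{\mathcal K}\nc{\CW}{\mathcal W}
\nc{\fg}{\mathfrak g}\nc{\fh}{\mathfrak h}\nc{\fm}{\mathfrak m}\nc{\fu}{\mathfrak u}
\nc{\fE}{\mathfrak E}\nc{\fG}{\mathfrak G}
\nc{\sG}{\mathsf G}\nc{\Go}{\mathsf G_{\bar0}}
\nc{\gev}{\mathbf g_{\bar0}}\nc{\godd}{\mathbf g_{\bar1}}
\nc{\Gr}{\on{Gr}}\nc{\IC}{\on{IC}}\nc{\Rep}{\on{Rep}}\nc{\Sph}{\on{Sph}}
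\nc{\Sym}{\on{Sym}}\nc{\Ext}{\on{Ext}}\nc{\RHom}{\on{RHom}}\nc{\Av}{\on{Av}}
\nc{\Vac}{\on{Vac}}\nc{\Res}{\on{Res}}\nc{\pt}{\mathrm{pt}}\nc{\perf}{\mathrm{perf}}
\nc{\SO}{\on{SO}}\nc{\Sp}{\on{Sp}}\nc{\SL}{\on{SL}}\nc{\GL}{\on{GL}}
\nc{\PGL}{\on{PGL}}\nc{\SOSp}{\on{SOSp}}
\nc{\modu}{\text{-}\mathrm{mod}}\nc{\ol}{\overline}\nc{\ul}{\underline}
\nc{\iso}{\xrightarrow{\ \sim\ }}

\begin{document}

\title[Satake equivalence for degenerate supergroups]
{Satake equivalence for degenerate orthosymplectic and exceptional supergroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the degenerate Gaiotto equivalence for the orthosymplectic supergroups of all ranks and
for the exceptional supergroups. It identifies representations of a degenerate supergroup with
equivariant $D$-modules of Whittaker type on an affine Grassmannian. We also prove a version with
loop rotation, which is governed by the Weyl algebra of the odd part of the Lie superalgebra.
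\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Orthosymplectic Satake equivalence in all ranks}
Let $\sG$ be a basic classical supergroup with Lie superalgebra $\gev\oplus\godd$. Its degeneration
$\ul\sG$ is obtained by declaring all brackets of odd elements to be zero. A conjecture of
D.~Gaiotto realizes $D^b\Rep(\ul\sG)$ by $D$-modules on an affine Grassmannian that are equivariant
for an arc group and satisfy a Whittaker condition for a unipotent loop group. After Koszul
duality this is an instance of the local conjecture of~\cite{bzsv}.

For $\GL(M|N)$ the equivalence is proved in~\cite{bfgt,ty1}. In the orthosymplectic case it is
known for the three series with trivial unipotent group: $\SOSp(2n|2n)$ and $\SOSp(2n|2n-2)$
in~\cite{bft1}, and $\SOSp(2n+1|2n)$ in~\cite{bft2}. The other ranks correspond to the Bessel and
Fourier--Jacobi models of higher corank. These cases, and those of $\on F(4)$ and $\on G(3)$, appear
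as conjectures in~\cite[\S\S1.2, 3.5.2, 3.5.3]{bft2}, and to our knowledge they have remained open;
see~\cite[Conjecture 1.1.2]{ty2} and~\cite[\S1.2]{fu}. The papers~\cite{bfkt,me} concern the
opposite direction of the duality.

We prove the equivalence for $\SOSp(M|2n)$ with arbitrary $M,n\geq1$, and for $\on D(2,1;\alpha)$,
$\on F(4)$ and $\on G(3)$ (Theorem~\ref{main}). Together with~\cite{bfgt,ty1}, this covers all the
basic classical Lie superalgebras. In each of our cases we also describe the loop rotation
equivariant category. Such a description was known for the two series of~\cite{bft1}, and it is
new even for $\SOSp(2n+1|2n)$.

As in~\cite{bf,bfgt,bft1,bft2}, the problem is to compute the de-equivariantized Ext algebra $\fE$
of the unit object. Those papers use equivariant cohomology and invariant theory. We use the
quantization $\fE_\hbar$ instead. A dimension estimate shows that $\fE$ is nonnegatively graded and
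contains $\godd$ in degree~1. The hard Lefschetz theorem and fusion show that these elements obey
the Heisenberg relations in $\fE_\hbar$. Therefore $\Sym(\godd)$ splits off as a tensor factor of
$\fE$, and the moment map forces the other factor to be trivial. Formality then follows from
Brion's theorem on horizontal forms. The main theorems of~\cite{bft1,bft2} are used only to list
the irreducible objects for a Levi subgroup.

Several ideas are borrowed. The compact approximation of~\S\ref{realization} adapts Raskin's
adolescent Whittaker construction~\cite{r1} to a nonregular nilpotent. Lemma~\ref{cone} is the
fundamental example of Bernstein and Lunts~\cite{bl}; contracting slices were used for relative
Satake categories in~\cite{cy}. Commutativity is proved by fusion, in the spirit of~\cite{bfn}.
Flatness and commutativity of such algebras are predicted in~\cite[\S8]{bzsv}, see also~\cite{lw}.
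The splitting in~\S\ref{weyl} is a graded form of the product decomposition in Poisson geometry,
cf.~\cite{ka}.

\subsection{Further generalizations}
Three things are not proved here. First, we do not show that the equivalence is monoidal for the
fusion product, as~\cite[Theorem 2.5.1(c)]{bft2} does for $\SOSp(2n+1|2n)$. Second, we prove
compatibility with the abelian Satake categories and identify the action of the Ext groups between
their objects, but we make no claim about higher coherences for the action of the derived Satake
categories. Third, we do not address the quantum conjecture~\cite[Conjecture 3.1.1]{bft2}.

\section{A coherent realization of the Gaiotto categories}

\subsection{Gaiotto categories}
\label{setup}
\subsubsection{The data}
Put $\bO=\BC[\![t]\!]\subset\bF=\BC(\!(t)\!)$. Let $G$ be a semisimple group and $(e,h,f)$ an
$\mathfrak{sl}_2$-triple in $\fg$, possibly zero. The element $h$ defines a grading
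$\fg=\bigoplus\fg(i)$ and a parabolic subgroup $P=MU$ with $\fm=\fg(0)$ and $\fu=\fg(>0)$.
Let $H\subset M$ be a connected reductive subgroup centralizing the triple, and let
$\kappa\in\{0,\frac12\}$. We consider the following cases.

\begin{center}\footnotesize
\begin{tabular}{c|l|l|c|l|l|l}
&$\sG$&$G$&$\kappa$&$e$&$H$&$G^\vee,\ H^\vee$\\ \hline
1&$\SOSp(2n+1|2k)$&$\Sp_{2n}$&$0$&$(2n-2k,1^{2k})$&$\Sp_{2k}$&$\SO_{2n+1},\ \Sp_{2k}$\\
2&$\SOSp(2k+1|2n)$&$\Sp_{2n}$&$\frac12$&$(2n-2k,1^{2k})$&$\Sp_{2k}$&$\Sp_{2n},\ \SO_{2k+1}$\\
3&$\SOSp(2k|2n)$&$\SO_{2n+1}$&$0$&$(2n-2k+1,1^{2k})$&$\SO_{2k}$&$\Sp_{2n},\ \SO_{2k}$\\
4&$\SOSp(2n|2k)$&$\SO_{2n}$&$0$&$(2n-2k-1,1^{2k+1})$&$\SO_{2k+1}$&$\SO_{2n},\ \Sp_{2k}$\\
5&$\on D(2,1;\alpha)$&$\PGL_2^2$&$0$&$0$&$\PGL_2$&$\SL_2^2,\ \SL_2$\\
6&$\on F(4)$&$\on{PSp}_6$&$0$&$(3,3)$&$\PGL_2$&$\on{Spin}_7,\ \SL_2$\\
7&$\on G(3)$&$\on G_2$&$0$&short root&$\SL_2$&$\on G_2,\ \SL_2$
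\end{tabular}
\end{center}

\noindent Here $1\leq k\leq n$, except that $k=0$ is allowed in row~2 and $k=n$ is excluded in
row~4. In row~5 the subgroup $H$ is diagonal. We have $\Go=G^\vee\times H^\vee$. The module $\godd$
is the tensor product of the defining representations of the factors (the spin representation for
$\on{Spin}_7$). It carries an invariant symplectic form $\omega$.

\subsubsection{Weyl algebra}
Rows 1 and 2 with $k=n$ will be called the \emph{mirabolic case}. There $U=1$, and we put
$W=\BC^{2n}$. In all other cases we put $W=\fg(1)$, with the symplectic form $(f,[-,-])$. If
$W\neq0$, then $H=\Sp(W)$.

Let $\CW$ be the completed Weyl algebra of $W_\bF$, and let $\Vac$ be its vacuum module, generated
by a vector killed by $W_\bO$. The category $\CW\modu$ is equivalent to that of $D$-modules on
$W_\bF/W_\bO$. The group $H_\bF\ltimes U_\bF$ acts on it; see~\cite[\S10]{r2}
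and~\cite[\S\S2.1.1, 3.1]{bft2}. The factor $H_\bF$ acts at level $-\frac12$ if $W\ne0$. The factor
$U_\bF$ acts through the Heisenberg group of $W_\bF$, and $\fg(\geq2)_\bF$ acts by the exponential of
\[\psi(x)=\Res\,(f,x)\,dt.\]
Let $g\in H_\bF$, and let $u\in U_\bF$ have image $w\in W_\bF$. Then
\begin{equation}\label{vac}
\RHom_\CW(\Vac,ug\Vac)\simeq\BC\big[-\dim W_\bO/(W_\bO\cap gW_\bO)\big]
\quad\text{if }w\in W_\bO+gW_\bO,
\end{equation}
and this complex vanishes otherwise. Indeed, the computation reduces to that of Ext groups
between delta-modules and the structure sheaf of an affine line.

\subsubsection{Satake equivalence}
Let $\Sph_G$ be the category of locally compact $G_\bO$-equivariant $D$-modules on $\Gr_G$ at level
$\kappa$. Let $\Sph_H$ be the same for $H$, at level $\kappa-\frac12$ if $W\neq0$ and at level $0$
otherwise. Their hearts are $\Rep(G^\vee)$ and $\Rep(H^\vee)$ by~\cite{mv,ly}. We denote the
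irreducible objects by $\IC_\theta$ and $\IC_\zeta$, for dominant coweights $\theta$ of $G$ and
$\zeta$ of $H$. There are monoidal equivalences of dg-categories
\begin{equation}\label{satake}
\Sph_G\simeq D^{G^\vee}_\perf(\Sym(\fg^\vee[-2])),\qquad
\Sph_H\simeq D^{H^\vee}_\perf(\Sym(\fh^\vee[-2])),
\end{equation}
see~\cite{bf,dlyz} and~\cite[\S2.1.2]{bft2}.

We need one object explicitly. The smallest Schubert variety of $\Sp_{2n}$ other than the base
point is the closure of an orbit of dimension $2n$. It meets the big cell in $\BC^{2n}/\pm1$. At a
half-integral level, its IC sheaf is there the anti-invariant part of the direct image of
$\BC_{\BC^{2n}}[2n]$. In particular it is clean.

\subsubsection{The categories}
We denote by $\CC$ the category of locally compact objects in
\[\big(\on D\modu_\kappa(\Gr_G)\otimes\CW\modu\big)^{H_\bO\ltimes U_\bF},\]
that is, of the objects that become compact when the $H_\bO$-equivariance is forgotten. Its unit
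object is $E_0=\Av_!^{U_\bF}(\delta\boxtimes\Vac)$, where $\delta$ is supported at the base point.
The category $\Sph_H$ acts on $\CC$ on the left, and $\Sph_G$ acts on the right. We write $V*\CF$
for the resulting action of $V\in\Rep(\Go)$.

Let $c\in\Gm$ act by the substitution $t\mapsto c^2t$, composed with $h(c)$ on $G$ and with the
scalar $c$ on $W$. This action has weight $i+2j$ on $\fg(i)t^j$, so it preserves $\psi$. Adding
$\Gm$-equivariance, we get a category $\CC_\hbar$ that is linear over
$H^\bullet_{\Gm}(\pt)=\BC[\hbar]$.

\subsection{The main theorem}
Let $\fG^\bullet$ be the polynomial algebra $\Sym(\godd)$ with generators in degree~1. Let
$\fG^\bullet_\hbar$ be the $\BC[\hbar]$-algebra with the same generators and the relations
$xy-yx=\hbar\,\omega(x,y)$. Both have zero differential. Let $\Lambda$ be the exterior algebra of
$\godd$, and let $\varkappa\colon D^{\Go}_{\rm fd}(\Lambda)\iso D^{\Go}_\perf(\fG^\bullet)$ be the
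Koszul equivalence~\cite[\S2.2]{bft1}. The $t$-structure on $\CC$ is described
in~\S\ref{realization}.

\begin{thm}\label{main}
The following holds for every row of the table.

\textup{(a)} There are equivalences of module categories over $\Rep(\Go)$
\[\Phi\colon D^{\Go}_\perf(\fG^\bullet)\iso\CC,\qquad
\Phi_\hbar\colon D^{\Go}_\perf(\fG^\bullet_\hbar)\iso\CC_\hbar,\]
taking the free module of rank one to $E_0$. The homomorphism $\Sym(\gev[-2])\to\fG^\bullet$ induced
by~\eqref{satake} is the comoment map, up to a nonzero scalar on each simple or one-dimensional
factor of $\gev$.

\textup{(b)} The equivalence $\Phi\circ\varkappa$ is $t$-exact. The objects
$\IC_\zeta*E_0*\IC_\theta$ form a complete list of irreducibles of $\CC^\heartsuit$, without
repetitions.

\textup{(c)} We have $\CC\simeq D^b(\CC^\heartsuit)$, and there is a $t$-exact equivalence
$D^b\Rep(\ul\sG)\simeq\CC\otimes_{\on{Vect}}\on{SVect}$.
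\end{thm}

The proof is completed in~\S\ref{proof}.

\subsection{$D$-module realization}
\label{realization}
In the mirabolic case, $\CC$ is a category of holonomic $D$-modules with finite-dimensional
supports on $\Gr_G\times W_\bF/W_\bO$; see~\cite[\S\S2.2, 2.6]{bft2}. In that case we put $\CC_r=\CC$
and $K_r=H_\bO$ for all $r$. In the rest of this subsection we exclude it.

Let $U_\infty\subset U_\bF$ be the subgroup with Lie algebra $\fg(1)_\bO\oplus\fg(\geq2)_\bF$. The
category $\CW\modu$ is induced from the character $\psi$ of $U_\infty$. So, with a suitable sign of
$\psi$, the functor $\RHom_\CW(\Vac,-)$ realizes $\CC$ by $(H_\bO\ltimes U_\infty,\psi)$-equivariant
$D$-modules on $\Gr_G$.

For a real number $r\geq2$, give $\fg(i)t^j$ the depth $j+ri/2$. Let $G_{r,\geq s}$ and $G_{r,>s}$ be
the corresponding Moy--Prasad subgroups of $G_\bF$. Put
\[U_r=U_\infty\cap G_{r,\geq0},\qquad K_r=H_\bO\cdot U_r\cdot G_{r,>r-1}.\]
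The functional $\psi$ is concentrated in depth $r-1$, so it defines a character of $K_r$. We have
$K_r=U_rH_\bO P^-_r$, where $P^-_r$ is the intersection of $G_{r,>r-1}$ with the loop group of the
opposite parabolic. As $r$ grows, the groups $U_r$ exhaust $U_\infty$ and the groups $P_r^-$ shrink
to $1$. Let $\CC_r$ be the category of coherent $(K_r,\psi)$-equivariant complexes on $\Gr_G$.

\begin{prop}\label{approx}
For $r<r'$, the functor $\Av_!^{U_{r'}}\colon\CC_r\to\CC_{r'}$ is defined, fully faithful and
$t$-exact up to a shift, and it preserves irreducibility. The functors
$\Av_!^{U_\infty}\colon\CC_r\to\CC$ are fully faithful, and $\CC$ is the union of their images. All
these functors commute with $\Sph_G$. The same holds with $\Gm$-equivariance.
\end{prop}

\begin{proof}
The group $K_r$ changes only at a discrete set of values of $r$, so for the first claim it suffices
to cross one such value. Let $K^-$ be the group just before $r$, and let $K'=K^-\cap K_r$. Then
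$K^-=K'G_{r,\geq r-1}$ and $K_r=AK'$, where $A\subset U_r$ is the finite-dimensional unipotent group
generated by the root subgroups of depth~$0$.

The vector group $\BV=G_{r,\geq r-1}/G_{r,>r-1}$ acts on the $G_{r,>r-1}$-equivariant $D$-modules. By
Fourier transform, these form a category over $\BV^*$, and $\psi$ defines the point $f\in\BV^*$. The
$(K^-,\psi)$-equivariant objects are exactly the $(K',\psi)$-equivariant objects supported at $f$.
The stabilizer of $f$ in $K_r$ is $K'$, because $\on{ad}f$ is injective on $\fu$. The orbit
$K_rf=Af$ is closed, because $A$ is unipotent.

Hence induction from $K'$ to $K_r$ identifies the $(K^-,\psi)$-equivariant objects with the
$(K_r,\psi)$-equivariant objects supported on $Af$. In the Fourier picture, this functor is a smooth
pullback followed by the direct image under a closed embedding. So it computes both the $!$- and
the $*$-averaging up to a shift. It is $t$-exact up to a shift, and its image is closed under
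subquotients.

For $\CF,\CG\in\CC_r$ we have $\Av_!^{U_\infty}\CG=\on{colim}_{r'}\Av_!^{U_{r'}}\CG$. By compactness,
\[\RHom(\Av_!^{U_\infty}\CF,\Av_!^{U_\infty}\CG)
=\on{colim}_{r'}\RHom(\Av_!^{U_{r'}}\CF,\Av_!^{U_{r'}}\CG)=\RHom(\CF,\CG).\]
The right adjoints of the functors $\Av_!^{U_\infty}$ are the $*$-averagings over $P_r^-$. They are
continuous, and they are jointly conservative since $P^-_r$ shrinks to $1$. So the images generate,
and every compact object lies in one of them. Here the compactness arguments are made after
forgetting the $H_\bO$-equivariance, which the construction does not use. Finally, left averaging
commutes with right convolution.
\end{proof}

Thus $\CC$ and $\CC_\hbar$ get $t$-structures, which we normalize so that $E_0$ lies in the heart.
The group $P^-_r$ acts trivially on any given Schubert variety once $r$ is large. So an irreducible
holonomic object is, for $r\gg0$, the minimal extension from an orbit of $U_rH_\bO$. We will see
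in~\S\ref{irreducibles} that all objects of $\CC$ are holonomic.

\subsection{Restriction to the Levi subgroup}
Fix a Borel subgroup $TN\subset P$ such that $T\cap H$ is a maximal torus of $H$. Put
$S^\eta=N_\bF t^\eta\subset\Gr_G$, so that $\ol{S^\eta}=\bigcup_{\eta'\leq\eta}S^{\eta'}$. Let
$\rho,\rho_M,\rho_H$ be the half-sums of positive roots of $G,M,H$. For a coweight $\nu$ of $H$, let
$\nu^+$ be its $M$-dominant conjugate. Since $H\subset[M,M]$, we have $\rho(\nu^+)=\rho_M(\nu^+)$.

Every point of $\Gr_G$ has the form $um$, with $u\in U_\bF$ and a unique $m\in\Gr_M$. Let $Y_a$ be
the set of points for which $\det(m|\fu)$ has valuation $a$. The unions $Y_{\leq a}$ are closed. Put
$\CC_M=(\on D\modu_\kappa(\Gr_M)\otimes\CW\modu)^{H_\bO}$, and consider the following condition on an
object of $\CC_M$:
\begin{equation}\label{R}
\text{its fiber at every point $m$ is equivariant under $mU_\bO m^{-1}$.}
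\end{equation}

\begin{lem}\label{levi}
\textup{(a)} Restriction identifies the equivariant objects on $Y_a$ with the objects of $\CC_M$ on
$Y_a\cap\Gr_M$ that satisfy~\eqref{R}. It preserves irreducibility, and it is $t$-exact up to a shift
depending only on $a$.

\textup{(b)} For $a<0$ there are no nonzero equivariant objects on $Y_a$.

\textup{(c)} The functor $\Sph_H\to\CC$, $\CF\mapsto\CF*E_0$, is fully faithful and $t$-exact, and it
preserves irreducibility. The object $\CF*E_0$ is a clean extension from $U_\bF\Gr_H$, both in $\CC$
and in $\CC_r$ for $r\gg0$. Its $!$-fiber at $ug$ is $\CF_g\otimes ug\Vac$.
\end{lem}

\begin{proof}
(a) The group $U_\bF$ is transitive on the fibers of $Y_a\to\Gr_M$, with stabilizers
$mU_\bO m^{-1}$. This gives the identification. Consider an object as a $D$-module on $Y_a$, and its
restriction $\CF$ as a $D$-module on $\Gr_M\times W_\bF/W_\bO$. Up to an exponential factor of rank
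one, they have the same pullback to $U_\bF\times\Gr_M$, with fibers $\RHom_\CW(\Vac,u\CF_m)$. Both
projections are smooth with connected fibers. The relative dimension of $mU_\bO m^{-1}$ with respect
to $U_\bO$ is $-a$. This proves (a).

(b) If the fiber at $m$ is nonzero, then $\psi$ vanishes on $\on{Ad}(m)\fg(2)_\bO$. This means that
$f'=\on{Ad}(m)^{-1}f$ lies in $\fg_\bO$. So the determinant of
$(\on{ad}f')^i\colon\fg(i)_\bF\to\fg(-i)_\bF$ lies in $\bO$. This determinant is a nonzero constant
times $\det(m|\fg(i))^2$. Taking the product over $i>0$ gives $a\geq0$.

(c) The object $\CF*E_0$ is the $U_\bF$-averaging of the object on $\Gr_H$ with fibers
$\CF_g\otimes g\Vac$. The latter satisfies~\eqref{R}. The passage from $\CF$ to it is fully faithful,
$t$-exact and preserves irreducibility, since $\Vac$ is irreducible with $\RHom(\Vac,\Vac)=\BC$.
Now $U_\bF\Gr_H$ is closed in $Y_0$, and the boundary of $Y_0$ lies in $Y_{<0}$. So (c) follows from
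(a) and (b). For cleanness in $\CC_r$, note that an object of $\CC_r$ supported on $Y_{<0}$ averages
to zero by (b), and hence vanishes by Proposition~\ref{approx}.
\end{proof}

\subsection{De-equivariantized Ext algebra and its generators}
Put
\[\fE^\bullet=\bigoplus_{V}\Ext^\bullet_\CC(E_0,V*E_0)\otimes V^*,\]
the sum over the irreducible representations of $\Go$. Define $\fE_\hbar^\bullet$ in the same way from
$\CC_\hbar$. These are graded algebras with an action of $\Go$. The product of $a\colon E_0\to V*E_0$
and $b\colon E_0\to V'*E_0$ is $(V*b)\circ a$. By Lemma~\ref{levi}(c) and~\eqref{satake},
\begin{equation}\label{invariants}
\fE^{G^\vee}=\Sym(\fh^\vee[-2]),\qquad \fE_\hbar^{\Go}=H^\bullet_{H\times\Gm}(\pt).
\end{equation}

\begin{prop}\label{low}
We have $\fE^{<0}=0$ and $\fE^0=\BC$. Each irreducible constituent of $\godd$ occurs in $\fE^1$
exactly once. The same holds for $\fE_\hbar$.
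\end{prop}

\begin{proof}
The multiplicity spaces of $\fE$ are the groups $\Ext^\bullet(E_0*\IC_\theta,\IC_\zeta*E_0)$. By
adjunction, such a group is the $H_\bO$-equivariant cohomology of the complex
\[\CH=\mathbb D\IC_\theta\otimes^!\RHom_\CW(\Vac,\IC_\zeta*E_0)\]
on $\ol\Gr{}^\theta_G$. The groups $H$ and $\Gm$ are connected, so the lowest nonzero cohomology can
be computed non-equivariantly. This treats $\fE$ and $\fE_\hbar$ at once.

\emph{The estimate.} By Lemma~\ref{levi}(c), the cohomology is filtered by the contributions of the
$!$-restrictions of $\CH$ to the strata
\[Z_{\eta,\nu}=\Gr_G^\eta\cap U_\bF\Gr_H^\nu,\qquad \eta\leq\theta,\quad \nu\leq\zeta.\]
Let $s\in\{0,1,2\}$ be the number of strict inequalities here. Put
$d_W(\nu)=\dim W_\bO/(W_\bO\cap t^\nu W_\bO)$. By~\eqref{vac} and the support conditions for IC
sheaves, the $!$-fibers of $\CH$ on $Z_{\eta,\nu}$ lie in degrees at least
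$2\rho(\eta)+2\rho_H(\nu)+d_W(\nu)+s$.

By~\cite[Theorem 3.2]{mv}, $\dim(S^{\nu^+}\cap\Gr_G^\eta)\leq\rho(\eta+\nu^+)$. This intersection
contains a fibration over an open part of $\Gr_M^{\nu^+}$. The base has dimension $2\rho(\nu^+)$, and
the fibers are isomorphic to $U_\bF t^\nu\cap\Gr_G^\eta$. Hence
\begin{equation}\label{dim}
\dim Z_{\eta,\nu}\leq\rho(\eta)-\rho(\nu^+)+2\rho_H(\nu).
\end{equation}
A holonomic complex on $Z$ with $!$-fibers in degrees $\geq b$ has cohomology in degrees
$\geq b-2\dim Z$. So $Z_{\eta,\nu}$ contributes only in degrees $\geq d(\nu)+s$, where
\[d(\nu)=2\rho(\nu^+)-2\rho_H(\nu)+d_W(\nu)=\tfrac12\sum\nolimits_\beta|\beta(\nu)|\]
and $\beta$ runs over the weights of $H$ in $\fm/\fh\oplus W$. In every row, $d(\nu)\geq1$ for
$\nu\neq0$. In particular $\fE^{<0}=0$.

\emph{Degree $0$.} A contribution requires $\zeta=0$ and an irreducible component
$C\subset Z_{\theta,0}$ of dimension $\rho(\theta)$. By~\eqref{vac}, $C$ must lie in $U_\infty\cdot1$.
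Moreover, a certain rank one connection must be trivial on an open part of $C$. This connection is
the product of $\exp(\pm\psi)$ and a local system of order at most two. So $\psi$ is constant on $C$.

Let $\on{res}\colon C\to\fg(2)$ be the residue of the $\fg(2)$-component, so that
$\psi=(f,\on{res})$. The variety $C$ is $M$-stable, and $\on{res}$ is $M$-equivariant. The action of
$h$ shows that $\psi|_C=0$. Since $\on{Ad}(M)f$ spans $\fg(-2)$, we get $\on{res}=0$. Every simple
root of $G$ has degree $0$, $1$ or $2$. It follows that the nondegenerate character of $N_\bF$ vanishes
on $C$, which is a component of $S^0\cap\Gr_G^\theta$ of dimension $\rho(\theta)$.

Such a component gives a nonzero class in the top compactly supported cohomology of
$S^0\cap\ol\Gr{}_G^\theta$, with coefficients in the untwisted IC sheaf tensored with this character.
By~\cite[Theorem 1]{fgv}, that cohomology vanishes for $\theta\neq0$. So $\theta=0$, and $\fE^0=\BC$.

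\emph{Degree $1$, for $H\neq1$.} Inspection of the table shows that there is one dominant $\zeta$ with
$d(\zeta)=1$, or two if $H=\SO_2$. Let $\theta$ be the $G$-dominant conjugate of $\zeta$. The
representations of $\Go$ with highest weights $(\theta,\zeta)$ are exactly the constituents of
$\godd$. Both coweights are minuscule or quasi-minuscule, so the only strata are $Z_{\theta,\zeta}$,
$Z_{\theta,0}$ and $Z_{0,0}$.

We have $S^\zeta\cap\Gr_G^\theta=N_\bO t^\zeta$. Hence the open stratum $Z_{\theta,\zeta}$ is the orbit
of $t^\zeta$ under $H_\bO U_\bO$, and its dimension attains the bound~\eqref{dim}. On this orbit $\CH$
is a shifted equivariant local system of rank one. It is trivial, because the stabilizer is
connected. So the lowest cohomology of this stratum is one-dimensional and lies in degree~$1$.

In rows 3--6 the coweight $\zeta$ is minuscule, and in rows 1 and 7 the sheaf $\IC_\zeta$ is clean. In
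these rows nothing else contributes. In row~2 the sheaf $\IC_\theta$ is clean, so only $Z_{\theta,0}$
remains. Now $U_\bF\cdot1$ is the attractor of the base point under $h$, so it meets
$\ol\Gr{}^\theta_G$ in $\BC^{n-k}/\pm1\subset\BC^{2n}/\pm1$. Thus $Z_{\theta,0}$ contributes in degrees at
least $2n+1-2(n-k)\geq3$, and does not affect degree~$1$.

\emph{Degree $1$, for $H=1$.} This is row~2 with $k=0$, and $\godd=\BC^{2n}$. The description of
$\IC_\theta$ in~\S\ref{setup} identifies the cohomology of $\CH$ with the anti-invariant part of
$H^\bullet_{\rm DR}(\BC^n,\exp(x_n^2))$. It is spanned by the class of $dx_n$, in degree~$1$.
\end{proof}

From now on we regard $\godd$ as a subspace of $\fE_\hbar^1$ and of $\fE^1$.

\subsection{Irreducibles}
\label{irreducibles}
We use Mochizuki's theorem~\cite{mo}: the direct image of a semisimple holonomic $D$-module under a
projective morphism has semisimple cohomology modules and satisfies the relative hard Lefschetz
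theorem.

Let $\zeta$ be dominant for $H$ and let $\theta$ be dominant for $M$. Consider the convolution
$\IC_\zeta*(\delta\boxtimes\Vac)*\IC^M_\theta$ in $\CC_M$. The convolution morphism of $M$ is an
isomorphism over $\Gr_M^{\zeta^++\theta}$, so the restriction of our object to this orbit is
irreducible. Let $L^M_{\zeta,\theta}$ be its minimal extension. For general $x\in M$, the point
$t^\zeta xt^\theta$ lies in this orbit, and the fiber of $L^M_{\zeta,\theta}$ there is $t^\zeta\Vac$ up
to a shift.

\begin{lem}\label{cartan}
Every irreducible holonomic object of $\CC_M$ is of the form $L^M_{\zeta,\theta}$.
\end{lem}

\begin{proof}
In rows 1 and 2, $M$ is the product of a torus and $H$. The claim follows
from~\cite[Theorem 2.5.1, Corollary 2.13.2]{bft2}, which say that the above convolutions are
exactly the irreducibles of the symplectic mirabolic category. In rows 3 and 4, $M$ is the product
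of a torus and $\SO_{l+1}$, where $H=\SO_l$. The same statement for this pair
is~\cite[Theorem 2.2.1, Corollary 2.6.3]{bft1}.

In rows 5 and 6, each component of $\Gr_M$ is a component of $\Gr_{\PGL_2}^2$. A point of it and the
base point of $\Gr_H$ give three vertices of the tree of $\PGL_2(\bF)$. The $H_\bO$-orbit is determined
by the lengths of the legs of the tripod they span. For $t^\zeta xt^\theta$ these lengths are $\zeta$ and
the two components of $\theta$. The stabilizer is a quotient of the unit group of an $\bO$-order in
$\on{Mat}_2(\bF)$, so it is connected. This proves the claim.

In row 7, $M=\GL_2$, and the $H_\bO$-orbits in a component of $\Gr_M$ are indexed by the distance
$l$ from the base vertex. The stabilizer of a point is generated by the torus $\bO^\times$ and the two
root subgroups with parameters in $\bO$ and in $t^l\bO$. Use the Schr\"odinger model, in which
$\CW$-modules are $D$-modules on $\bF$. Equivariance under the first root subgroup means support on
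$\bO$. Equivariance under the second means that the Fourier transform is supported on
$t^{-\lfloor l/2\rfloor}\bO$. So we get $\bO^\times$-equivariant $D$-modules on
$\bO/t^{\lfloor l/2\rfloor}$, and there are $\lfloor l/2\rfloor+1$ irreducible ones. They are the
modules $t^\zeta\Vac$, where $\zeta$ is $j$ times the coroot and $0\leq 2j\leq l$. These are the fibers
of the objects $L^M_{\zeta,\theta}$.
\end{proof}

\begin{prop}\label{irr}
The objects $L_{\zeta,\theta}=\IC_\zeta*E_0*\IC_\theta$, for $\zeta$ and $\theta$ dominant for $H$ and
$G$, are irreducible objects of $\CC^\heartsuit$. They are pairwise non-isomorphic, and every object
of $\CC^\heartsuit$ is a finite extension of them. The same holds in $\CC_\hbar$.
\end{prop}

\begin{proof}
By Lemma~\ref{levi}(c), $\IC_\zeta*E_0$ is an irreducible holonomic object of some $\CC_r$. Apply
Mochizuki's theorem and Deligne's splitting criterion to its convolution with $\IC_\theta$. We see
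that $L_{\zeta,\theta}$ is a direct sum of shifted irreducibles, with the shifts symmetric about $0$.
By Proposition~\ref{low},
$\on{Hom}(V*E_0,V'*E_0)=(V^*\otimes V'\otimes\fE^0)^{\Go}=\on{Hom}_{\Go}(V,V')$. Hence the
$L_{\zeta,\theta}$ are irreducible, lie in the heart, and are pairwise non-isomorphic.

An irreducible holonomic object of $\CC$ is the minimal extension from some $Y_a$. By
Lemmas~\ref{levi}(a) and~\ref{cartan}, it is determined by an object $L^M_{\zeta,\theta}$
satisfying~\eqref{R}. We call $(\zeta,\theta)$ its label, and we claim that $\theta$ is $G$-dominant.

Condition~\eqref{R} at $t^\zeta xt^\theta$ says that $\Vac$ is equivariant under
$xt^\theta U_\bO t^{-\theta}x^{-1}$. This group contains the root subgroups with Lie algebras
$t^{\alpha(\theta)}\bO\cdot\on{Ad}(x)e_\alpha$. If $\alpha$ has degree $1$, this lattice must lie in
$W_\bO$, so $\alpha(\theta)\geq0$. If $\alpha$ has degree $2$, then $\psi$ must vanish on it. Since
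$(f,\on{Ad}(x)e_\alpha)\neq0$ for general $x$, again $\alpha(\theta)\geq0$. This proves the claim.

Now we count. For $b\geq0$, let $Y^b$ be the union of the sets $U_\bF\Gr_M^\eta$ over the $M$-dominant
$\eta$ with $\rho(\eta)\leq b$. It is closed, being the intersection of the $M_\bO$-translates of
$\bigcup_{\rho(\eta)\leq b}S^\eta$. Let $I_b$ be the finite set of dominant pairs $(\zeta,\theta)$ with
$\rho(\zeta^++\theta)\leq b$. An irreducible supported on $Y^b$ has its label in $I_b$, so there are at
most $|I_b|$ of them. On the other hand, $\ol\Gr{}_H^\zeta\cdot\ol\Gr{}_G^\theta$ is contained in $Y^b$
for $(\zeta,\theta)\in I_b$. So the $|I_b|$ objects $L_{\zeta,\theta}$ are supported on $Y^b$. Hence they
exhaust the holonomic irreducibles.

In particular, only finitely many $K_r$-orbits in a given Schubert variety carry a nonzero
equivariant $D$-module. A coherent $D$-module has a nonzero fiber at a general point of its support.
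By induction on the support, all objects of $\CC_r$ are holonomic, and hence of finite length.
Finally, the $L_{\zeta,\theta}$ are $\Gm$-equivariant by construction, and $\Gm$ is connected. This
gives the claim for $\CC_\hbar$.
\end{proof}

\subsection{Hard Lefschetz}

\begin{lem}\label{cone}
Let $\Gm$ contract an affine variety $Z$ to a point $i\colon o\hookrightarrow Z$. Let $\CF$ be a
semisimple equivariant holonomic $D$-module on $Z$ with no summand supported at $o$. Then
$H^\bullet_{\Gm}(i^!\CF)$ is free over $\BC[\hbar]$, and the composition of equivariant Ext groups
\[\Ext^1(\CF,\delta_o)\otimes\Ext^1(\delta_o,\CF)\to\Ext^2(\delta_o,\delta_o)=\BC\hbar\]
is a perfect pairing.
\end{lem}

\begin{proof}
Put $A=H^\bullet_{\Gm}(i^!\CF)$, $B=H^\bullet_{\Gm}(i^*\CF)$ and
$Q=H^\bullet_{\Gm}(Z\smallsetminus o,\CF)$. By the contraction principle~\cite{dg},
$B=H^\bullet_{\Gm}(Z,\CF)$. So we have a long exact sequence $A\to B\to Q\to A[1]$.

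The quotient $(Z\smallsetminus o)/\Gm$ is projective, and $\hbar$ is a nonzero multiple of an ample
class. Hard Lefschetz gives $\hbar^j\colon Q^{-1-j}\iso Q^{-1+j}$. Since $A$ vanishes in degrees
$\leq0$, we have $B^j=Q^j$ for $j\leq-1$. As $Q$ is generated in these degrees, $B\to Q$ is
surjective, and $A$ is its kernel.

The non-equivariant stalk $\ol B$ lies in degrees $\leq-1$. By the Gysin sequence, the kernel of
$\hbar$ on $B$ lies in degrees $\leq-2$. But in those degrees $B=Q$, and $\hbar$ is injective on $Q$.
So $B$ is free and generated in degrees $\leq-1$, and its submodule $A$ is free.

It follows that $B^1=\hbar B^{-1}$ and $A^1=\hbar R$, where $R\subset Q^{-1}=B^{-1}$ is the primitive
part. The space $R$ maps isomorphically onto $B^{-1}/\hbar B^{-3}=\ol B{}^{-1}$. Finally,
$\Ext^1(\CF,\delta_o)$ is dual to $\ol B{}^{-1}$, and the pairing is
$\phi\otimes\hbar b\mapsto\hbar\,\phi(b)$.
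\end{proof}

If $H=\SO_2$, we need a slightly larger symmetry group. The involution
$(\text{reflection},-1)\in\on S(\on O_2\times\on O_{2n-1})\subset G$ centralizes the triple and inverts
$H$. Left translation by it extends the action of $\Go$ on $\fE_\hbar$ to
$\Gamma=G^\vee\times\on O_2$. In all other cases we put $\Gamma=\Go$. Then $\godd$ is always an
irreducible $\Gamma$-module, and its invariant bilinear forms are the multiples of $\omega$.
By~\eqref{invariants}, $(\fE_\hbar^2)^\Gamma=\BC\hbar$.

\begin{prop}\label{flat}
The algebra $\fE_\hbar$ is free over $\BC[\hbar]$, and $\fE=\fE_\hbar/\hbar$. The $\Gamma$-invariant
component of the product $\godd\otimes\godd\to\fE_\hbar^2$ is a nonzero multiple of $\hbar\,\omega$.
\end{prop}

\begin{proof}
Let $L=V*E_0$ with $V$ irreducible and nontrivial, and realize $L$ and $E_0$ in some $\CC_r$. The object
$E_0$ is the clean extension from the orbit of the base point $o$. The stabilizer of $o$ in $K_r$ is an
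extension of $H$ by a pro-unipotent group. So, up to a shift,
$\Ext^\bullet_{\CC_\hbar}(E_0,L)=H^\bullet_{H\times\Gm}(i_o^!L)$.

The group $\Gm$ has weight $i-2j$ on the summand $\fg(i)t^{-j}$ of $T_o\Gr_G$. If this weight is
nonnegative, the summand is tangent to the orbit $K_r\cdot o$. In the mirabolic case, all the weights
on $W_\bF/W_\bO$ are negative too. Let $T_H=T\cap H$. In a $K_r$-stable variety containing the
supports, choose an affine $T_H\times\Gm$-stable slice $Z$ to the orbit at $o$. All weights of $\Gm$
on $T_oZ$ are negative. After discarding the components that miss $o$, the slice is contracted to
$o$, and the level $\kappa$ is trivialized on it. The action map $K_r\times Z\to\Gr_G$ is smooth onto
its image (with $\Gr_G\times W_\bF/W_\bO$ as the target in the mirabolic case). So, after the same
shift, $E_0|_Z=\delta_o$, and $L|_Z$ satisfies the hypotheses of Lemma~\ref{cone}.

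Consider a minimal free model of $R\Gamma_{T_H\times\Gm}(i_o^!L)$ over
$H^\bullet_{T_H\times\Gm}(\pt)$. By Lemma~\ref{cone}, its differential vanishes on the line spanned by
any cocharacter of $T_H\times\Gm$ that contracts $Z$. These lines are Zariski dense, so the
differential is zero and the cohomology is free. Taking invariants of the Weyl group, we see that
$\Ext^\bullet_{\CC_\hbar}(E_0,L)$ has no $\hbar$-torsion. For $L=E_0$ this is clear. The Gysin sequence
now gives $\fE=\fE_\hbar/\hbar$.

Let $V$ be a constituent of $\godd$. The invariant component of the product is computed by the
composition $E_0\to L[1]\to E_0[2]$. The two $\Ext^1$ groups are nonzero by Proposition~\ref{low}. They
do not change when we restrict to $Z$ and keep only the $\Gm$-equivariance. By Lemma~\ref{cone}, the
coefficient of $\hbar$ in the composition is nonzero.
\end{proof}

\subsection{Fusion}
We call an element of $\fE_\hbar$ \emph{homogeneous} if it has a definite degree and a definite
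character of the center of $\Go$.

\begin{prop}\label{comm}
For homogeneous $a,b\in\fE_\hbar$ we have $ab-\epsilon(a,b)\,ba\in\hbar\fE_\hbar$. Here
$\epsilon(a,b)=\pm1$ is bimultiplicative in the degrees and central characters of $a$ and $b$.
\end{prop}

\begin{proof}
We use the Beilinson--Drinfeld family over the line $\BA^1$ with coordinate $y$,
cf.~\cite[\S2.3]{bft2}. In~\S\ref{setup}, replace $\bO$ and $\bF$ by the rings $\bO_y$ and $\bF_y$ of
functions on the formal and punctured formal neighborhoods of the divisor $t(t-y)=0$. Replace the
residue by the sum of residues, and let $\Gm$ scale $y$ like $t$. We get a category of
$\Gm$-equivariant objects over $\BA^1$. Its $!$-restriction $i^!$ to $y=0$ recovers the setting of
$\CC_\hbar$, and over $y\neq0$ it factorizes into two copies of the one-point category.

A representation $V$ acts in two ways, $V_0*{}$ and $V_y*{}$, by modifications at $0$ and at $y$. Both
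actions specialize to $V*{}$. The evident isomorphism $V_0*V'_y\simeq V'_y*V_0$ over $y\neq0$ extends
over $\BA^1$, and it specializes to the fusion commutativity constraint. By the construction of the
Satake equivalences~\cite{mv,ly}, this constraint is the flip times a sign that is bimultiplicative in
the central characters. We will not need the value of this sign.

Let $E$ be the $*$-extension of the family of vacuum modules on the $U_{\bF_y}$-orbit of the base
section. By Lemma~\ref{levi}(b), applied fiberwise, the boundary of this orbit carries no objects.
Hence $i^!E=E_0$, and
\[\RHom(E,\CF)=\RHom(\omega_\CB,\CK(\CF)).\]
Here $\CB$ is the quotient of $\BA^1$ by $(H_{\bO_y}\ltimes U_{\bO_y})\rtimes\Gm$, with dualizing sheaf
$\omega_\CB$. The complex $\CK(\CF)$ is $\RHom_\CW(\Vac,-)$ applied to the $!$-restriction of $\CF$ to the
base section.

By base change, $\CK(V_0*E)$ is an integral over the modifications at $0$ only. The lattices involved
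lie between $t^lW_{\bO_y}$ and $t^{-l}W_{\bO_y}$ for some $l$, and
$t^{-l}\bO_y/t^l\bO_y=(t^{-l}\bO/t^l\bO)\otimes\BC[y]$. So the integrand is the one for $V*E_0$, constant
in $y$. Thus $\CK(V_0*E)$ is the pullback of $\CK(V*E_0)$ under the restriction of arcs to the disc at
$0$. Pulling back, we extend any $a\in\Ext_{\CC_\hbar}(E_0,V*E_0)$ to a class $a_0\in\Ext(E,V_0*E)$. It
satisfies $i^!a_0=a$, and it equals $a\boxtimes\on{id}$ over $y\neq0$. In the same way, using the
coordinate $t-y$, we extend $b\in\Ext_{\CC_\hbar}(E_0,V'*E_0)$ to $b_y\in\Ext(E,V'_y*E)$.

Put
\[\gamma=(V_0*b_y)\circ a_0-(-1)^{\deg a\deg b}(V'_y*a_0)\circ b_y.\]
This class vanishes over $y\neq0$. So, as a morphism out of $\omega_\CB$, it factors through
$i_*i^*\omega_\CB$. Therefore $i^!\gamma$ factors through $i^!\omega_\CB\to i^*\omega_\CB$. The latter map is
the Euler class of the normal line to $y=0$, which is a multiple of $\hbar$. Since $i^!\gamma$ is
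$ab-\epsilon(a,b)ba$, the proposition follows.
\end{proof}

\subsection{The moment map}
The equivalences~\eqref{satake} give an equivariant map $\mu\colon\gev\to\fE^2$. For $\fg^\vee$ we need its
quantum version. At level $0$ this is contained in~\cite{bf}; the following argument works at both
levels.

\begin{lem}\label{moment}
After rescaling on the simple factors, $\mu|_{\fg^\vee}$ lifts to a map $\mu\colon\fg^\vee\to\fE^2_\hbar$
such that $[\mu(\xi),a]=\hbar\,\xi\cdot a$ for all $a\in\fE_\hbar$.
\end{lem}

\begin{proof}
Write $S_V$ for the object of $\Sph_G$ attached to $V\in\Rep(G^\vee)$. By~\eqref{satake}, the Ext groups
between these objects lie in even degrees. So their $\Gm$-equivariant versions are free over $\BC[\hbar]$
and reduce to them modulo $\hbar$. Let $\mathsf m\colon\mathbf 1\to S_{\fg^\vee}[2]$ be the unique
equivariant lift of the canonical morphism.

The morphisms $\mathsf m*\on{id}_V$ and $\on{id}_V*\mathsf m$ agree modulo $\hbar$, up to the flip. So
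their difference is $\hbar\,\delta_V$, for a map $\delta_V\colon V\to\fg^\vee\otimes V$ of representations.
These maps are natural in $V$ and satisfy the Leibniz rule. By Tannakian duality, $\delta_V$ is the
action of $\fg^\vee$, multiplied by a scalar on each simple factor.

Suppose that one of these scalars is zero. Then the Casimir element of that factor acts on every
$\IC_\theta$ in the same way from the left and from the right. This element of $H^4_{G\times\Gm}(\pt)$
is $q+\text{const}\cdot\hbar^2$, with $q$ a nonzero invariant quadratic form on the Cartan subalgebra.
On the equivariant fiber at $t^\theta$, the two actions differ by the substitution
$x\mapsto x\pm2\hbar\theta$. For general $\theta$ this changes $q$, a contradiction.

So all the scalars are nonzero. Now apply the natural transformation $\mathsf m$, which commutes with the
action of $\Sph_H$, to a morphism $a\colon E_0\to V*E_0$. This gives the required formula.
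\end{proof}

\subsection{The algebra $\fE_\hbar$ is a Weyl algebra}
\label{weyl}

\begin{thm}\label{algebra}
After rescaling, the embedding $\godd\subset\fE^1_\hbar$ extends to equivariant isomorphisms
$\fG^\bullet_\hbar\iso\fE^\bullet_\hbar$ and $\fG^\bullet\iso\fE^\bullet$. Under the latter, $\mu$ is the
comoment map, up to a nonzero scalar on each factor of $\gev$.
\end{thm}

\begin{proof}
\emph{Step 1: the Heisenberg relations.} The constituents of $\godd$ have the same central character
modulo squares. So $\epsilon(x,a)$ does not depend on the homogeneous element $x\in\godd$. Let $\sigma$ be
the automorphism $a\mapsto\epsilon(x,a)a$ of $\fE_\hbar$.

Suppose that $\sigma=-1$ on $\godd$. By Propositions~\ref{comm} and~\ref{low},
$xy+yx\in\hbar\fE_\hbar^0=\BC\hbar$ for $x,y\in\godd$. This is a symmetric $\Gamma$-invariant form, so it is
zero. Then $\godd$ generates a finite-dimensional algebra. But this algebra contains $\hbar$ by
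Proposition~\ref{flat}, and $\hbar$ is not nilpotent. Hence $\sigma=1$ on $\godd$.

Thus $xy-yx$ lies in $\BC\hbar$, and so it equals its own $\Gamma$-invariant component. By
Proposition~\ref{flat}, it is a nonzero multiple of $\hbar\,\omega(x,y)$. After rescaling, we obtain a
homomorphism $\fG_\hbar^\bullet\to\fE^\bullet_\hbar$.

\emph{Step 2: the splitting.} For $x\in\godd$, define operators on $\fE_\hbar$ by
\[l_xa=xa,\qquad r_xa=\sigma(a)x,\qquad\partial_x=(l_x-r_x)/\hbar.\]
The last one is well defined by Propositions~\ref{flat} and~\ref{comm}. We have $[l_x,r_y]=0$ and
$[l_x,l_y]=-[r_x,r_y]=\hbar\,\omega(x,y)$. Hence $[\partial_x,\partial_y]=0$ and
$[\partial_x,l_y]=\omega(x,y)$.

So $\fE$ is a module over the algebra of differential operators on $\on{Spec}\fG^\bullet$. The operators
$\partial_x$ have degree $-1$, so they are locally nilpotent by Proposition~\ref{low}. By Kashiwara's
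lemma, multiplication gives an isomorphism of $\Go$-modules
\[\fG^\bullet\otimes\fE'\iso\fE,\qquad\fE'=\bigcap\nolimits_x\ker\partial_x=\BC\oplus\fE'_+,\]
where $\fE'_+$ lies in positive degrees. We have to show that $\fE'_+=0$.

\emph{Step 3: the invariants of $G^\vee$.} By~\eqref{invariants}, $\fE^{G^\vee}$ is generated by its part of
degree~2, which has dimension $\dim\fh^\vee$. The quadratic Hamiltonians of $\fh^\vee$ span a subspace of
$(\fG^2)^{G^\vee}$ of the same dimension. Hence $\fE^{G^\vee}\subset\fG^\bullet$, and $\mu|_{\fh^\vee}$ is as
claimed. It follows that
\begin{equation}\label{noinv}
(\fG^\bullet\otimes\fE'_+)^{G^\vee}=0.
\end{equation}

\emph{Step 4: the moment map of $G^\vee$.} For $\xi\in\fg^\vee$, let $q(\xi)\in\fG^2_\hbar$ be the quadratic
Hamiltonian, so that $[q(\xi),x]=\hbar\,\xi\cdot x$ for $x\in\godd$. By Lemma~\ref{moment},
$\mu(\xi)-q(\xi)$ commutes with $\godd$. Its reduction modulo $\hbar$ therefore defines an equivariant map
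$\fg^\vee\to\fE'_+$. Every simple ideal of $\fg^\vee$ is a self-dual module that occurs in $\fG^2$.
By~\eqref{noinv}, this map is zero. So $\mu(\xi)-q(\xi)\in\BC\hbar$, and $[q(\xi),a]=\hbar\,\xi\cdot a$ for
all $a\in\fE_\hbar$.

For $x,y\in\godd$ we have
\[[xy,a]=(l_xl_y-r_yr_x)a=\hbar\,(l_x\partial_y+r_y\partial_x)a.\]
Divide by $\hbar$ and reduce modulo $\hbar$. We conclude that $\fg^\vee$ acts trivially on $\fE'$.
Now~\eqref{noinv} gives $\fE'_+=0$.

Thus $\fG^\bullet=\fE^\bullet$. The algebras $\fG_\hbar^\bullet$ and $\fE^\bullet_\hbar$ are free over
$\BC[\hbar]$ and bounded below, so the map between them is an isomorphism as well.
\end{proof}

\subsection{Formality}
Let $\CA_\hbar=\bigoplus_V\RHom_{\CC_\hbar}(E_0,V*E_0)\otimes V^*$. This is a $\Go$-equivariant dg-algebra
over $\BC[\hbar]$. Its derived specialization at $\hbar=0$ is the analogous dg-algebra $\CA$ for $\CC$.

We use Brion's theorem~\cite{br}. Let a reductive group act on a smooth affine variety with smooth
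categorical quotient. Then every invariant form that is horizontal, that is, killed by contraction
with the action vector fields, is a pullback from the quotient.

\begin{prop}\label{formal}
The dg-algebras $\CA_\hbar$ and $\CA$ are $\Go$-equivariantly formal.
\end{prop}

\begin{proof}
Since $\fG_\hbar^\bullet$ is free over $\BC[\hbar]$ and $\Go$ is reductive, $\CA_\hbar$ has an equivariant
$\BC[\hbar]$-linear minimal model $(\fG_\hbar^\bullet,m_2,m_3,\ldots)$. The element $-1$ of a symplectic
factor of $\Go$ acts on $\fG^j_\hbar$ by $(-1)^j$. As $m_p$ has degree $2-p$, it vanishes for odd $p$. All
the cochains used below have even degree, so no Koszul signs arise.

Suppose that $m_j=0$ for $2<j<p$, where $p\geq4$ is even. Then $m_p$ is a Hochschild cocycle. It suffices
to show that it is a coboundary. Indeed, it is then the coboundary of an equivariant cochain, and it
can be removed by an $A_\infty$-isomorphism whose only higher component has arity $p-1$. The infinite
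composition of these isomorphisms converges.

Let $\ol m_p$ be the reduction of $m_p$ modulo $\hbar$. By the Hochschild--Kostant--Rosenberg theorem, its
class is given by its antisymmetrization $\pi$. This is an invariant $p$-vector field on
$\on{Spec}\fG^\bullet$ with quadratic coefficients.

The algebra $\CA$ is the inner endomorphism algebra of $E_0$ for the action of $\Sph_G\otimes\Sph_H$.
By~\eqref{satake}, it is represented by a dg-algebra over $\Sym(\gev[-2])$. So each $\mu(\xi)$, for
$\xi\in\gev$, is represented by a central cocycle. It therefore extends to a Hochschild cocycle
$c=c_0+c_1+\cdots$ of the minimal model of $\CA$, with $c_0=\mu(\xi)$ and $c_j$ of arity $j$. In arity
$p-1$, the cocycle equation reads
\[[\ol m_p,c_0]+[\ol m_2,c_{p-2}]=0.\]
Antisymmetrization kills the second term. Hence the contraction of $\pi$ with $d\mu(\xi)$ is zero.

By Theorem~\ref{algebra}, the symplectic form turns $\pi$ into an invariant horizontal $p$-form. It has
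weight $p+2$ under dilations. By~\eqref{invariants}, $(\fG^\bullet)^{\Go}=\Sym(\fh^\vee[-2])^{H^\vee}$ is a
polynomial ring on generators of degree at least~$2$. By Brion's theorem, a nonzero invariant
horizontal $p$-form has weight at least $2p$. Since $2p>p+2$, we get $\pi=0$.

It follows that the class of $m_p$ in $HH^p_{\BC[\hbar]}(\fG_\hbar^\bullet)$ is divisible by $\hbar$. The Koszul
resolution computes this Hochschild cohomology by the polynomial de Rham complex of
$\on{Spec}\fG^\bullet$, tensored with $\BC[\hbar]$, with the differential $\hbar\,d$. By the Poincar\'e lemma,
$\hbar$ kills $HH^p$ for $p>0$. So the class of $m_p$ is zero. This proves formality of $\CA_\hbar$, and
specialization gives that of $\CA$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
\label{proof}
By Proposition~\ref{irr}, the objects $V*E_0$ generate $\CC$. This category is idempotent complete,
because it has a bounded $t$-structure. So the functor $\bigoplus_V\RHom(E_0,V*-)\otimes V^*$ identifies
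$\CC$ with the category of perfect equivariant $\CA$-modules, compatibly with the action of $\Rep(\Go)$.
The same argument applies to $\CC_\hbar$ and $\CA_\hbar$. Now Theorem~\ref{algebra} and
Proposition~\ref{formal} give (a).

The Koszul equivalence takes an irreducible $\Go\ltimes\Lambda$-module $V$ to $V\otimes\fG^\bullet$, and $\Phi$
takes this to $V*E_0$. By Proposition~\ref{irr}, $\Phi\circ\varkappa$ is a bijection on irreducible objects.
Both hearts have finite length, so (b) follows.

Finally, $D^{\Go}_{\rm fd}(\Lambda)$ is the bounded derived category of its heart, and its tensor product
with $\on{SVect}$ is $D^b\Rep(\ul\sG)$. So (c) follows from (b). \qed

\section{Complements}

\subsection{$S$-duals}
The algebra $\fE^\bullet$ is the Plancherel algebra, in the terminology of~\cite[\S8]{bzsv}, of the
Hamiltonian $G\times H$-variety $(T^*G\times W)/\!\!/U$. Theorem~\ref{algebra} says that its spectrum, with
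the Poisson bracket coming from loop rotation, is the symplectic vector space $\godd$. This confirms the
$S$-duals stated in the remarks of~\cite[\S\S3.1, 3.3, 3.4]{bft2}.

\subsection{Costalks}
Let $d_1,\ldots,d_l$ be the degrees of the basic invariants of $H$. Normalize the costalks at the base
point $o$ so that the costalk of $E_0$ lies in degree $0$.

\begin{cor}
For every irreducible representation $V$ of $\Go$,
\[\sum_j\dim H^j\big(i_o^!(V*E_0)\big)\,q^j
=\prod_{i=1}^l(1-q^{2d_i})\cdot\sum_j\dim\big(V\otimes\Sym^j\godd\big)^{\Go}\,q^j.\]
\end{cor}

\begin{proof}
The proof of Proposition~\ref{flat} shows that the equivariant costalk $\Ext^\bullet_\CC(E_0,V*E_0)$ is free
over $H^\bullet_H(\pt)$, and that it reduces to the ordinary costalk modulo the augmentation ideal. By
Theorem~\ref{algebra}, it equals $(V\otimes\fG^\bullet)^{\Go}$.
\end{proof}

\begin{thebibliography}{BFGT}

\bibitem[BZSV]{bzsv} D.~Ben-Zvi, Y.~Sakellaridis, A.~Venkatesh, \emph{Relative Langlands duality},
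arXiv:2409.04677.

\bibitem[BL]{bl} J.~Bernstein, V.~Lunts, \emph{Equivariant sheaves and functors}, Lecture Notes in
Math.\ 1578, Springer, 1994.

\bibitem[BF]{bf} R.~Bezrukavnikov, M.~Finkelberg, \emph{Equivariant Satake category and
Kostant--Whittaker reduction}, Mosc.\ Math.\ J.\ 8 (2008), 39--72.

\bibitem[BFGT]{bfgt} A.~Braverman, M.~Finkelberg, V.~Ginzburg, R.~Travkin, \emph{Mirabolic Satake
equivalence and supergroups}, Compos.\ Math.\ 157 (2021), 1724--1765.

\bibitem[BFKT]{bfkt} A.~Braverman, M.~Finkelberg, D.~Kazhdan, R.~Travkin, \emph{Relative Langlands
duality for $\mathfrak{osp}(2n+1|2n)$}, arXiv:2412.20544.

\bibitem[BFN]{bfn} A.~Braverman, M.~Finkelberg, H.~Nakajima, \emph{Ring objects in the equivariant
derived Satake category arising from Coulomb branches}, arXiv:1706.02112.

\bibitem[BFT1]{bft1} A.~Braverman, M.~Finkelberg, R.~Travkin, \emph{Orthosymplectic Satake
equivalence}, Commun.\ Number Theory Phys.\ 16 (2022), 695--732.

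\bibitem[BFT2]{bft2} A.~Braverman, M.~Finkelberg, R.~Travkin, \emph{Orthosymplectic Satake
equivalence, II}, arXiv:2207.03115.

\bibitem[Br]{br} M.~Brion, \emph{Differential forms on quotients by reductive group actions},
Proc.\ Amer.\ Math.\ Soc.\ 126 (1998), 2535--2539.

\bibitem[CY]{cy} T.-H.~Chen, L.~Yi, \emph{Singularities of orbit closures in loop spaces of symmetric
varieties}, arXiv:2310.20006.

\bibitem[DLYZ]{dlyz} G.~Dhillon, Y.~W.~Li, Z.~Yun, X.~Zhu, \emph{Endoscopy for affine Hecke categories},
preprint.

\bibitem[DG]{dg} V.~Drinfeld, D.~Gaitsgory, \emph{On a theorem of Braden}, Transform.\ Groups 19 (2014),
313--358.

\bibitem[FGV]{fgv} E.~Frenkel, D.~Gaitsgory, K.~Vilonen, \emph{Whittaker patterns in the geometry of
moduli spaces of bundles on curves}, Ann.\ of Math.\ 153 (2001), 699--748.

\bibitem[Fu]{fu} H.~Fu, \emph{Derived Weil representation and relative Langlands duality},
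arXiv:2603.26058.

\bibitem[Ka]{ka} D.~Kaledin, \emph{Symplectic singularities from the Poisson point of view},
J.~Reine Angew.\ Math.\ 600 (2006), 135--156.

\bibitem[LW]{lw} S.~Liu, Z.~Wang, \emph{Higher period integrals and derivatives of $L$-functions},
arXiv:2504.00275.

\bibitem[Ly]{ly} S.~Lysenko, \emph{Moduli of metaplectic bundles on curves and theta-sheaves},
Ann.\ Sci.\ \'Ec.\ Norm.\ Sup\'er.\ 39 (2006), 415--466.

\bibitem[Me]{me} D.~Mezer, \emph{Towards the relative Langlands duality for orthosymplectic pairs},
arXiv:2606.03187.

\bibitem[MV]{mv} I.~Mirkovi\'c, K.~Vilonen, \emph{Geometric Langlands duality and representations of
algebraic groups over commutative rings}, Ann.\ of Math.\ 166 (2007), 95--143.

\bibitem[Mo]{mo} T.~Mochizuki, \emph{Wild harmonic bundles and wild pure twistor $D$-modules},
Ast\'erisque 340 (2011).

\bibitem[R1]{r1} S.~Raskin, \emph{$W$-algebras and Whittaker categories}, Selecta Math.\ 27 (2021),
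Paper 46.

\bibitem[R2]{r2} S.~Raskin, \emph{Homological methods in semi-infinite contexts}, arXiv:2002.01395.

\bibitem[TY1]{ty1} R.~Travkin, R.~Yang, \emph{Untwisted Gaiotto equivalence}, arXiv:2201.10462.

\bibitem[TY2]{ty2} R.~Travkin, R.~Yang, \emph{Iwahori Gaiotto conjecture for cotangent type},
arXiv:2610.08243.

\end{thebibliography}

\end{document}
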